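# Weighted Linear Matroid Intersection in Matrix Multiplication Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a cascade for matroid optimization that resembles the cascading lazy updates of Jiang, Song, Weinstein and Zhang for linear programming. Our cascade keeps one stale basis for each scale of the weights. The scales are optimized as independent copies of the matroid, and the resulting error telescopes when each level catches up with the level below it.

Combined with a dimension reduction by random hubs, this solves weighted linear matroid intersection exactly in $\tilde O(nr^{\omega-1+\epsilon}\log W)$ operations, for every fixed $\epsilon>0$. Here $n$ is the number of elements, $r$ is the rank, and $W$ bounds the integer weights. Up to the factor $r^\epsilon\log W$, this is the cost of the unweighted problem. Earlier algorithms either paid a factor $W$ or took $\tilde O(nr^{(7-\omega)/(5-\omega)}\log W)$ time (Gabow and Xu, 1996). For $\omega=9/4$, the exponent of $r$ drops from about $1.73$ to $1.25+\epsilon$.

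## 1 Introduction

In *weighted linear matroid intersection*, each of $n$ elements $e$ has two vectors $a_e,b_e\in\mathbb F^r$ and an integer weight $w_e$ with $|w_e|\le W$. A *common base* is a set of $r$ elements whose $a$-vectors and $b$-vectors both form bases. The task is to find a common base of minimum weight. Special cases include the assignment problem, minimum arborescences, and minimum spanning trees with color constraints.

Without weights, Harvey [Har09] solves the problem in $O(nr^{\omega-1})$ operations, the cost of Gaussian elimination on the input. With weights, there have been two options. Algebraic algorithms keep this running time but multiply it by about $W$ [Har07, HKK19]. The scaling algorithm of Gabow and Xu [GX96] depends only on $\log W$, but takes $nr^{5/3}$ time even if $\omega=2$.

**Matrix multiplication time with large weights.** For the assignment problem, the analogous gap was closed by interior point methods [CLS19, CKL+22]. Those methods do not apply directly here. The base polytope has exponentially many facets, and the field may be finite. We close the gap for all linear matroids.

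**Theorem 1.1 (Informal statement of Theorem 4.1).** For every $\epsilon>0$, a randomized algorithm solves weighted linear matroid intersection exactly in $\tilde O(nr^{\omega-1+\epsilon}\log W)$ operations.

The algorithm also returns a certificate of optimality. We count field operations, and the hidden factors grow very quickly as $\epsilon\to0$.

**Organization.** Section 2 describes the cascade, Section 3 reviews earlier work, and Section 4 outlines the algorithm. All proofs are in the appendix. Section A collects tools, Sections B and C treat costs that are carried by single elements, Section D analyzes the cascade, and Section E proves the main theorem.

## 2 Correcting a relaxation by cascading lazy bases

The data structure of [JSWZ21] splits a sequence of updates into levels with geometric thresholds. Each level holds a stale version of the matrix, and occasionally catches up with the next finer level. A block triangular factorization lets a level work without touching the others. Our cascade has a similar shape, with scales of the weights as levels.

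Let $p$ be a weight vector on one matroid, and let $B$ be a minimum base. Replacing $i\in B$ by $j$ costs $p_j-p_i$. This may be tiny while $p_i$ and $p_j$ are huge, so the weights cannot be rounded individually.

**Block triangular levels.** Cut the weight axis into dyadic intervals. Level $\ell$ allows only exchanges that cross the midpoint $m$ of an interval of length $2^\ell$. Such an exchange costs
$$p_j-p_i=|p_j-m|+|m-p_i|,$$
which is a sum of nonnegative costs on single elements. These costs can be rounded.

Level $\ell$ has its own reference base $B_\ell$, whose tableau is block triangular at the scale $2^{\ell-1}$. It chooses a base $Y_\ell$ by making exchanges from $B_\ell$. The levels together represent the vector
$$x=Y_0+\sum_{\ell=1}^L(Y_\ell-B_\ell).\tag{1}$$
Every base has this form. The converse fails, because several levels may use the same rank constraint at once.

**Cascading the references.** After optimizing over (1), we let every level catch up with the one below it, by setting $B_\ell^{\rm new}=Y_{\ell-1}$. Then
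$$x=Y_L+\sum_{\ell=1}^L(B_\ell^{\rm new}-B_\ell).\tag{2}$$
Over many rounds the sum in (2) telescopes, and $Y_L$ is a true base. So the relaxation is almost exact on average, after only polylogarithmically many rounds.

In [JSWZ21] the cascade saves time. Ours removes the error caused by treating the levels independently.

## 3 Background

### 3.1 Developments in linear matroid intersection

The table omits polylogarithmic factors. Over fields of characteristic zero, $\omega\le9/4$ [OAI26].

| Reference | Problem | Time |
|---|---|---|
| [GX96] | weighted, exact | $nr^{(7-\omega)/(5-\omega)}\log W$ |
| [Har07] | weighted, exact | $W^{1+\epsilon}nr^{\omega-1}$ |
| [Har09] | unweighted | $nr^{\omega-1}$ |
| [HKK19] | weighted, exact | $Wnr^{\omega-1}$ |
| [Ter26] | weighted, $(1-\epsilon)$-approximate, fixed $\epsilon$ | $\mathrm{nnz}+r^\omega$ |
| This paper | weighted, exact | $nr^{\omega-1+\epsilon}\log W$ |

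For general matroids, Ene and Nguyen [EN26] recently obtained $\tilde O(nr\log W)$ independence queries. That bound does not include the linear algebra needed to answer the queries.

### 3.2 Optimization: weight splitting and scaling

Frank [Fra81] certifies optimality by writing $w=p+q$ so that a common base is minimum for $p$ in the first matroid and for $q$ in the second. Scaling algorithms [GT89, SI95, GX96] add one bit of $w$ at a time and then repair the splitting. We keep this outer framework. In its usual form, a repair needs about $\sqrt r$ sequential passes over the tableau, which already costs $nr^{1.5}$.

### 3.3 Algebraic tools and sampling

Reading optimal duals from the inverse of a polynomial matrix is due to Sankowski [San09] and Harvey [Har07]. Using Laplace expansion as a multiple exchange property is classical [Gre73]. Cutting long paths at random hubs comes from [UY91, Zwi02].

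**Our approach.** The usual analysis of hubs fixes a decomposition of a flow into paths. A flow through a matroid has no such decomposition that is valid on all subsets. We replace it by a union bound over the possible frontiers of the flow (Claim B.2).

## 4 Technical overview

**Theorem 4.1 (Main result).** Fix $\epsilon>0$. Given an instance that has a common base, a randomized algorithm finds a minimum-weight common base and an optimal splitting with high probability. It uses
$$\tilde O\big(nr^{\omega-1+\epsilon}\log(2W)\big)$$
field operations and operations on $O(\log(nW))$-bit integers. A maximum-weight common independent set can be found in the same time.

Call $\beta$ *achievable* if instances with $m$ elements can be solved, with an optimal splitting, in $\tilde O(m^\beta\log(2W))$ operations. We assume an achievable $\beta$ and use it to improve itself. Fix small constants $\eta,\eta'>0$, and let $H=\Theta(r^\eta)$.

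### 4.1 Costs on single elements

Suppose each element has a nonnegative cost for being added or removed. We sample a $1/H$ fraction of the base as hubs, and we record the cost between hubs in a counter. Only $\tilde O(r/H)$ elements then carry weights. A Schur complement eliminates the others, and we recurse on what remains.

The counters create $\tilde O(H^2)$ copies of the matroid, so one recursive call makes only a $1/\tilde O(H^2)$ fraction of the available progress (Lemma B.1). Repeating it exhausts all cheap augmenting paths and permits a large dual step (Lemma C.1).

### 4.2 General costs

The cascade turns general reduced costs into costs on single elements. Nesting it to constant depth optimizes the dual in a box, up to any constant relative error (Lemma D.1). A recursion on the width of the box then removes the error (Lemma E.1).

### 4.3 Putting it all together

One bit of the weights costs
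$$r^{2\eta'}\cdot\tilde O\big(H^8nr^{\omega-1}+H^2(r/H)^\beta\big).\tag{3}$$
If $\beta>\omega\ge2$ and $n=O(r)$, suitable $\eta,\eta'$ make this polynomially smaller than $r^\beta$. Hence the infimum of the achievable exponents is at most $\omega$.

# Appendix

## A Preliminaries

**Conventions.** Let $\omega\in(2,3]$ be any exponent for which matrix multiplication takes $O(m^\omega)$ operations. The notation $\tilde O$ hides powers of $\log n$, with exponents that may depend on our constants. We assume $|\mathbb F|\ge n^c$ for a large constant $c$, since passing to an extension costs a polylogarithmic factor.

Each randomized subroutine fails with probability at most $n^{-c}$. We analyze ideal versions that never fail and take a union bound. Recursive calls return certificates, so repetition makes their failure probability equally small. Sets are identified with their indicator vectors.

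**Tableaux.** The *tableau* $K$ of a base $B$ expresses all columns in the basis $B$. The set $B-I+J$ is a base exactly when $K[I,J]$ is nonsingular. We call $B$ *tight* for $p$ if it has minimum $p$-weight, that is, if $p_i\le p_j$ whenever $K_{ij}\ne0$.

The tight bases form the *face matroid*, which is represented by zeroing the entries with $p_i<p_j$. Greedy bases, tableaux and face matroids take $\tilde O(nr^{\omega-1})$ operations to compute.

A *splitting* is a pair of integer vectors with $p+q=w$. Its *value* is the minimum $p$-weight of a base of the first matroid plus the minimum $q$-weight of a base of the second. Its *gap* is the optimum minus its value. A *tight pair* consists of two such minimum bases $B_1,B_2$, and its *deficiency* is $|B_1\setminus B_2|$.

**Fact A.1 (Laplace expansion).** For any partition of the columns of a nonsingular matrix, there is a partition of its rows that makes all diagonal blocks nonsingular. The same holds with rows and columns interchanged.

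**Fact A.2 ([Edm70, Fra81]).** The intersection of two base polytopes is integral. If a common base exists, then some splitting has gap zero, and both can be found in polynomial time.

**Fact A.3 ([Har09]).** A largest common independent set can be found with high probability in $\tilde O(nr^{\omega-1})$ operations.

### A.1 Two easy classes of weights

**Lemma A.4 (Few weighted elements).** Suppose all weights outside a set $U$ are zero, and some common base avoids $U$. Then the instance reduces, in $\tilde O(nr^{\omega-1})$ operations when $|U|=O(r)$, to one instance with $2|U|$ elements.

*Proof.* Let $X_0=\sum_{e\notin U}t_ea_eb_e^\top$, and define $Q\in\mathbb F^{U\times U}$ by $Q_{ef}=b_e^\top X_0^{-1}a_f$. For $S\subseteq U$, the coefficient of $\prod_{e\in S}t_e$ in $\det\sum_et_ea_eb_e^\top$ is $\det X_0\cdot\det Q[S,S]$. By Cauchy–Binet, this is a nonzero polynomial exactly when some common base meets $U$ in $S$.

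Substitute random values for the $t_e$ with $e\notin U$. No new set $S$ becomes feasible, and with high probability a fixed optimal set stays feasible.

For each $u\in U$, create an element with vectors $(\mathbf 1_u,\mathbf 1_u)$ and weight $0$, and an element with vectors $(Q\mathbf 1_u,\mathbf 1_u)$ and weight $w_u$. The common bases of this instance correspond to the nonsingular principal submatrices of $Q$. Extend the optimal $S$ using Fact A.3. ∎

The next lemma is in the spirit of [San09, Har07]. We include a proof.

**Lemma A.5 (Unit weights).** An instance with $m$ elements and weights in $\{-1,0,1\}$ can be solved in $\tilde O(m^\omega)$ operations.

*Proof.* Delete elements with a zero vector, and add $1$ to all weights. For random $t$ and $u$, solve
$$\Big(\sum_et_ez^{w_e}a_eb_e^\top\Big)x=u$$
over $\mathbb F(z)$. A nonsingular polynomial system of constant degree can be solved in $\tilde O(m^\omega)$ operations [Sto03]. Put $q_e=-\operatorname{ord}_z(b_e^\top x)$ and $p=w-q$. We show that this splitting has gap zero. Fact A.3, applied to the two face matroids, then finishes the proof.

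By the Schwartz–Zippel lemma we may treat $t,u$ as indeterminates. Fix an optimal base $B$, and change coordinates so that its vectors are unit vectors on both sides. For $i\in B$ and $j\notin B$, draw an arc $i\to j$ if $b_j(i)\ne0$, and an arc $j\to i$ if $a_j(i)\ne0$. Give vertex $i$ the length $-w_i$, and vertex $j$ the length $w_j$. By Fact A.2 there is no negative cycle. Let $\phi_i$ be the length of a shortest walk from $B$ to $i$, including both endpoints.

Expand $b_e^\top x$ as a power series in the variables $t_j$ with $j\notin B$. This is compatible with the expansion in $z$, because the lowest coefficient of the determinant contains the monomial $\prod_{i\in B}t_i$. The result is a sum over walks from $B$ to the support of $b_e$, in which the exponent of $z$ is the length of the walk.

Take a shortest such walk with the fewest vertices. Its monomial determines its start and its vertex set. Another walk with the same monomial would also be shortest, and would contain a chord of the first. Using this chord gives a shortest walk with fewer vertices. So the monomial does not cancel, and
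$$-q_e=\min\{\phi_i:b_e(i)\ne0\}.$$
It follows that $q_i\le q_j$ whenever $b_j(i)\ne0$. If $a_j(i)\ne0$, then $\phi_i\le-q_j+w_j-w_i$, which says $p_i\le p_j$. So $B$ is tight on both sides. ∎

### A.2 Labelled instances

We need a slightly more general problem that is closed under taking copies. A *labelled instance* consists of a linear matroid $M=M^+\oplus M^-$, integer weights $p$, and a label $\lambda(e)\in V$ for each element. Let $\sigma_e=\pm1$ indicate the side of $e$. The *imbalance* of $X$ is
$$\partial X=\sum_e\sigma_eX_e\mathbf 1_{\lambda(e)}-\partial_0,$$
where $\partial_0\in\mathbb Z^V$ is fixed, and the coordinates of $\partial X$ sum to zero for bases $X$. For $\xi\in\mathbb R^V$, define
$$\mathcal L(X,\xi)=p(X)+\langle\xi,\partial X\rangle,\qquad D(\xi)=\min_{X\text{ base}}\mathcal L(X,\xi),\qquad\Psi_\xi(X)=\mathcal L(X,\xi)-D(\xi).$$
We allow an additive constant in $p(X)$. We write $p+\sigma\xi$ for the weights $p_e+\sigma_e\xi_{\lambda(e)}$.

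An ordinary instance with a splitting is a labelled instance in which each element appears once on each side and is its own label. In that case $D(\pi)$ is the value of the splitting $(p+\pi,q-\pi)$.

Write $|d|=\|d\|_1/2$ and $\operatorname{osc}\xi=\max\xi-\min\xi$. Write $d'\sqsubseteq d$ if each $d'_v$ lies between $0$ and $d_v$.

A *state* is a labelled instance with a tight base $B$. Its deficiency is $F=|\partial B|$. Labels with positive imbalance have *excess*, and those with negative imbalance have *deficit*. A *move* is a base $X$ with $\partial X\sqsubseteq\partial B$. Its *value* is $F-|\partial X|$, and its *cost* is $p(X)-p(B)$. The state is *flat* if $p\le0$ on $B$ and $p\ge0$ off $B$. The cost of a move is then $\sum_{e\in X\triangle B}|p_e|$.

The *exchange graph* has vertex set $V$. Each entry $K_{ij}\ne0$ with $i\in B$ and $j\notin B$ gives an arc of length $p_j-p_i\ge0$. It runs from $\lambda(i)$ to $\lambda(j)$ in $M^+$, and in the opposite direction in $M^-$.

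**Lemma A.6.** Let $\ell$ be the distance from the excess labels to the deficit labels.

1. If $\ell\ge h$, we can compute $\pi\in\{0,\dots,h\}^V$ such that $B$ is tight for $p+\sigma\pi$, with $\pi=h$ on excess labels and $\pi=0$ on deficit labels.
2. If $\ell=0$, or if $\ell<\infty$ and the state is flat, there is a move of value $1$ and cost $\ell$.

*Proof.* For the first part, run Dijkstra's algorithm from the excess labels and put $\pi_v=\max(0,h-\operatorname{dist}(v))$. The triangle inequality gives tightness.

For the second part, take a shortest path with the fewest arcs. If $\ell=0$, work in the face matroid. In both cases, a nonzero entry linking an earlier arc's tail element to a later arc's head element would give a path that is no longer and has fewer arcs. So the corresponding submatrix of the tableau is triangular with nonzero diagonal, and all exchanges can be made together. ∎

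**Lemma A.7 (Unit steps).** Consider an ordinary instance with a splitting of gap at most $G$, and an integer $k\ge1$.

1. $\min_X\{p(X)+k|\partial X|\}=\max_{\pi\in[0,k]^V}D(\pi)$. We call this number $\mathrm{OPT}_k$, and we call $k$ the *prize*.
2. In $\tilde O(knr^{\omega-1})$ operations we can find a splitting of no smaller value and a tight pair of deficiency at most $G/k$.

*Proof.* Repeat the following $k$ times: make moves of cost zero while possible, then apply Lemma A.6(1) with $h=1$. The accumulated $\pi$ equals $k$ on the remaining excess labels and $0$ on the remaining deficit labels. Hence $D(\pi)=p(X)+k|\partial X|$ for the final base $X$. The opposite inequality in part 1 is immediate.

For part 2, replace each sequence of moves by one application of Fact A.3 to the face matroids, extending the result to a tight pair. The deficiency never increases, and each step raises the value by the current deficiency. ∎

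**Standing assumptions for Sections B–D.** All states have $\tilde O(n)$ elements, rank $\tilde O(r)$, and $\tilde O(1)$ elements per label. Their weights are $n^{O(1)}$, their imbalance lies in $\{-1,0,1\}^V$, and $F\le4r/H$. All prizes are $O(r)$. We put
$$\mathcal T=H^6nr^{\omega-1}+(r/H)^\beta.$$

## B Finding a cheap move through random hubs

For a flat state, the *gain* of a move at prize $h$ is $h\cdot\text{value}-\text{cost}$. Let $\Phi(h)$ be the maximum gain. This section proves the following lemma.

**Lemma B.1.** For a flat state and an integer $h\ge1$, we can find in $\tilde O(\mathcal T)$ operations a move whose gain at prize $48h$ is at least $\Phi(h)/C_0$, where $C_0=\tilde O(H^2)$.

### B.1 Networks

A *network* has $\rho$ nodes and a set of arcs. Arc $e$ has a tail vector $a_e\in\mathbb F^\rho$, a head vector $b_e\in\mathbb F^\rho$, and a cost $c_e$. An ordinary arc $u\to v$ has the vectors $\mathbf 1_u,\mathbf 1_v$.

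A *flow* is a triple $(J,P,P')$ of an arc set and two node sets such that $\mathbf a[P,J]$ and $\mathbf b[P',J]$ are nonsingular. Its *starts* are $P\setminus P'$, and its *ends* are $P'\setminus P$. There are also *sources*, on which all head vectors vanish, and *sinks*, on which all tail vectors vanish. A flow from $N$ sources to $N$ sinks has value $N$.

Maximizing gain at prize $h$ is an ordinary instance, which we call the *circulation instance*. Its elements are:

- the arcs, with their costs as weights;
- a loop $v\to v$ of weight $0$ at each node;
- $F$ *return arcs* of weight $-h$, whose tail vectors form a Cauchy matrix on the sinks, and whose head vectors form a Cauchy matrix on the sources.

All minors of a Cauchy matrix are nonzero. So a common base consists of a flow of some value $N$, any $N$ return arcs, and the loops at unused nodes.

A flat state gives a network $\mathcal N$. Its nodes are the elements of $B$, one source for each excess label, and one sink for each deficit label. Associate with each element its tableau column, and with each source or sink its unit vector and weight $0$.

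The *arrivals* at a label are its source, its elements in $M^+\setminus B$, and its elements in $M^-\cap B$. The *departures* are its sink and its other elements. For each arrival $x$ and departure $y$ at the same label, create an arc with the vector of $x$ as tail, the vector of $y$ as head, and cost $|p_x|+|p_y|$.

The two nonsingularity conditions say exactly that flipping the elements used gives a base. Pairing arrivals with departures says that this base is a move. So moves and source-to-sink flows correspond, with equal values and costs. The network has $\rho=\tilde O(r)$ nodes and $\tilde O(n)$ arcs.

### B.2 Hubs and ages

Make each node other than a source or sink a *hub*, independently with probability $1/H$. Let $\nu=\Theta(H\log n)$, with a large enough constant.

The network $\mathcal N_1$ has nodes $(v,t)$ for *ages* $0\le t\le2\nu$. For each $t<2\nu$, every arc has a copy of the same cost, with its tail at age $t$ and its head at age $t+1$. Each hub, source or sink $v$ also has a node $\bar v$. We add ordinary arcs of cost zero:

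- *entry arcs* $\bar v\to(v,t)$, for $t\le\nu$, if $v$ is a hub or source;
- *exit arcs* $(v,t)\to\bar v$, for all $t$, if $v$ is a hub or sink.

The barred sources and sinks are the sources and sinks of $\mathcal N_1$. Let $\Phi_1$ denote its maximum gain.

Before sampling, fix a flow $f$ in $\mathcal N$ with gain $\Phi(h)$. Let it have value $N$ and cost $c(f)$, and assume $N\ge1$.

**Claim B.2.** With high probability, the following holds for every set $R$ consisting of all sources and some hubs. There are sets of distinct arcs $J_0,\dots,J_{\nu-1}$ of $f$ such that, for each $0\le o\le\nu$, their copies at ages $o,\dots,o+\nu-1$, together with entry and exit arcs, form a flow in $\mathcal N_1$. This flow has $N$ starts, all of the form $\bar v$ with $v\in R$. At least $N/2$ of its ends are sinks, or nodes $\bar v$ for hubs $v\notin R$.

*Proof.* Consider each set $A$ of $N$ non-sink nodes from which the arcs of $f$ support a flow to the sinks. Fix one such flow $f_A=(J,P,P')$ with the fewest arcs. These choices do not depend on the hubs.

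We explore $f_A$, beginning with the active set $A_0=A$. At step $t$, apply Fact A.1 to the remaining tail matrix and the rows $A_t$. This gives arcs $J_t$ such that $\mathbf a[A_t,J_t]$ and its complementary submatrix are nonsingular. Apply Fact A.1 to the remaining head matrix and the columns $J_t$, obtaining rows $A'_{t+1}$. Delete the rows and columns used. Hubs and sinks in $A'_{t+1}$ retire, and the other nodes form $A_{t+1}$. All choices follow a fixed rule.

Each node of $A'_{t+1}$ is seen for the first time, so it retires with conditional probability at least $1/H$. If more than $N/2$ nodes are active after $\nu$ steps, then at least $\nu N/2$ such trials produced fewer than $N/2$ retirements. This has probability at most $e^{-\nu N/(16H)}$. There are at most $\rho^N$ sets $A$, so with high probability this happens for none of them.

Given $R$, choose $A\subseteq R$ for which $f_A$ has the fewest arcs. A candidate exists, namely the starts of $f$. We show that no node $v\in P\cap P'$ lies in $R$.

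Otherwise, delete row $v$ and a suitable arc from the head matrix, keeping it nonsingular. Then delete that arc and a suitable row $u$ from the tail matrix. If $u\notin A\cup\{v\}$, repeat with $u$ in the role of the deleted head row. The process stops with a flow from $N$ nodes of $A\cup\{v\}\subseteq R$ to the same sinks. It has fewer arcs, a contradiction.

Thus every retired hub lies outside $R$. Place $J_t$ at age $o+t$, add entry arcs for $A$, and add exit arcs for the retired nodes. The tail and head matrices are block triangular with nonsingular diagonal blocks, so this is the required flow. ∎

**Claim B.3.** With high probability, $\Phi_1(4h)\ge\Phi(h)$.

*Proof.* Take the circulation instance of $\mathcal N_1$ at prize $4h$, and keep only $N$ return arcs. Fix a splitting of gap zero. Let it split the loop at $v$ as $(y_v,-y_v)$, and the arc $e$ as $(\alpha_e,c_e-\alpha_e)$. Return arcs have $c_e=-4h$.

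For a non-integer $\tau$, call a node *high* if $y_v>\tau$, and *low* otherwise. Define
$$\mu^1_\tau=\operatorname{rank}\mathbf a[\text{high},\{e:\alpha_e<\tau\}],\qquad\mu^2_\tau=\operatorname{rank}\mathbf b[\text{low},\{e:\alpha_e-c_e>\tau\}],$$
and let $\mu_\tau=\mu_\tau^1+\mu_\tau^2$. The weight of a base exceeds the minimum by the integral, over all sublevel sets, of the rank of the set minus the number of base elements in it. Applying this on both sides to the base of all loops gives
$$\int\mu_\tau\,d\tau\le\Phi_1(4h).\tag{4}$$

Call an arc *cut* if $\alpha_e-c_e<\tau<\alpha_e$. Let $(J,P,P')$ be a flow without return arcs. Nonsingularity implies that $P$ has at most $|\{e\in J:\alpha_e>\tau\}|+\mu^1_\tau$ high nodes. It also implies that $P'$ has at least $|\{e\in J:\alpha_e-c_e>\tau\}|-\mu_\tau^2$ high nodes. Therefore
$$\#\text{high starts}-\#\text{high ends}\le\mu_\tau+\#\text{cut arcs in }J.\tag{5}$$

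Let $n_\tau\le N$ count the return arcs with $\alpha_e<\tau<\alpha_e+4h$. Then $\int n_\tau\,d\tau=4hN$.

Suppose $n_\tau>\mu_\tau$. By the Cauchy property, at most $\mu_\tau^1$ sinks are high, and at most $\mu_\tau^2$ sources are low. Let $R$ consist of the sources and the hubs $v$ with $\bar v$ high. For each offset $o$, the flow of Claim B.2 has at least $N-\mu_\tau^2$ high starts and at most $N/2+\mu_\tau^1$ high ends. By (5), it contains at least $N/2-2\mu_\tau$ cut arcs.

Different offsets use different copies of each arc. So, if $m_\tau$ counts all cut copies of arcs of $f$, then
$$n_\tau\le4\mu_\tau+\frac{2m_\tau}{\nu+1}.$$
This also holds when $n_\tau\le\mu_\tau$. Each of the $2\nu$ copies of $e$ is cut for a set of thresholds of measure $c_e$. Integrating and using (4) gives $4hN\le4\Phi_1(4h)+4c(f)$. ∎

### B.3 Moving the costs to the hubs

A *counter value* is an integer in $[0,24hF]$ with at most $\lceil\log_2(4\nu)\rceil$ significant bits. Rounding up to a counter value multiplies a number by at most $1+1/(2\nu)$.

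The network $\mathcal N_2$ has a copy of the nodes of $\mathcal N$ for each pair $(t,\chi)$ of an age and a counter value. The number of copies is $C=\tilde O(H^2)$. Its arcs are as follows.

- Arc $e$ has a copy of cost zero from $(t,\chi)$ to $(t+1,\chi')$, where $\chi'$ is $\chi+c_e$ rounded up, if this is in range.
- Entry arcs lead to counter value $0$.
- The exit arc from $(v,t,\chi)$ leads to a *port* $(v,\hat\chi)$. Here $\hat\chi$ is $\chi$ rounded up to a power of two, or $0$ if $\chi=0$.
- An ordinary arc of cost $\hat\chi$ leads from the port $(v,\hat\chi)$ to $\bar v$.

**Claim B.4.** The maximum gain of $\mathcal N_2$ at prize $24h$ is at least $\Phi_1(4h)$.

*Proof.* Take an optimal flow in $\mathcal N_1$. Its cost is at most $4hF$. We assign counter values in order of increasing age.

The arcs entering age $t$ already have values. Fact A.1, applied to the head matrix at that age, assigns values to the nodes used. Applied to the tail matrix, it then assigns values to the arcs leaving that age. Each resulting block is nonsingular, so we obtain a flow in $\mathcal N_2$.

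In one step, the sum of the continuing counters grows by the cost of the arcs used and then by a factor of at most $1+1/(2\nu)$. So the counters at the exits sum to at most three times the original cost, and none leaves the allowed range. The ports charge at most twice this sum. ∎

### B.4 Proof of Lemma B.1

In the circulation instance of $\mathcal N_2$, only the return arcs and the arcs leaving ports have nonzero weight. With high probability there are $\tilde O(r/H)$ of them. The loops form a common base that avoids them. So Lemma A.4 finds an optimal flow at prize $24h$ in $\tilde O(\mathcal T)$ operations.

Let this flow have value $N_2$ and cost $\Lambda\le24hN_2$. If $N_2=0$, then $\Phi(h)=0$ and we return the trivial move. Otherwise put $g=48hN_2-\Lambda$. By Claims B.3 and B.4,
$$g\ge\max\{\Phi(h),24hN_2\}.$$

Each copy $(t,\chi)$ is entered and left by equally many arcs. Hence the counter increments of all arcs used sum to the counters at the exits. It follows that the original costs of these arcs, counted with multiplicity, sum to at most $\Lambda$.

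We now project to the circulation instance of $\mathcal N$ at prize $48h$. In each copy, delete the entry arcs from the head matrix and the exit arcs from the tail matrix, each with its row. What remains, completed by loops, gives a base of the head matroid and a base of the tail matroid of $\mathcal N$. The return arcs give one more pair of bases.

Every arc appears equally often on the two sides. So does every loop, since entries and exits balance at each hub, and the return arcs balance them at sources and sinks. Averaging the $C+1$ bases gives a point in both base polytopes, of weight at most $-g/(C+1)$. By Fact A.2, the projected arcs support a common base of at most this weight.

To find one, keep only these arcs and the loops. Round all weights up to multiples of $u=g/(2\rho(C+1))$. This raises the weight of any base by at most $g/(2(C+1))$.

There are $O(\rho C)$ arcs, and their absolute weights sum to at most $3g$ before rounding. So the rounded absolute weights sum to $O(\rho C)$ in units of $u$. Subdivide each arc of nonzero weight into a path of arcs of weight $\pm1$, using new nodes, and apply Lemma A.5. This takes $\tilde O((\rho C)^\omega)$ operations and gives a move of gain at least $g/(2(C+1))$. ∎

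## C One dual step

Let $I=\lceil1/\eta'\rceil$ and $\kappa=48^I$. Both are constants.

**Lemma C.1.** Given a flat state and an integer $h\ge1$ with $hF\le4r$, we can compute the following in $\tilde O(r^{\eta'}H^2\mathcal T)$ operations:

- a move $B'$, whose deficiency we denote by $F'$;
- weights $p'$, obtained from $p$ by zeroing a set $Z\supseteq B\triangle B'$ with $\sum_{e\in Z}|p_e|\le\kappa h(F-F')$;
- a vector $\pi\in\{0,\dots,h\}^V$ such that $B'$ is tight for $p'+\sigma\pi$, with $\pi=h$ on the excess labels of $B'$ and $\pi=0$ on its deficit labels.

*Proof.* Whenever we make a move, we zero the weights of the flipped elements. This keeps the state flat.

Making a move reduces $\Phi(h')$ by at least the gain of that move at prize $h'$, for every $h'$. Indeed, composing it with any later move gives a move from the old state. The values add, and the cost is at most the sum of the two costs.

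Let $h_i=48^{I-i}h$ and $\Theta_i=h_0F/Q^i$, where $Q=48(5r)^{1/I}$. Initially $\Phi(h_0)\le\Theta_0$.

In stage $i=1,\dots,I$, call Lemma B.1 with prize $h_i$. If the returned move has gain at least $\Theta_i/C_0$ at prize $h_{i-1}$, make it and repeat. Otherwise end the stage. At that point $\Phi(h_i)<\Theta_i$.

Stage $i$ begins with $\Phi(h_{i-1})\le\Theta_{i-1}$, so it makes at most $C_0Q$ moves. Each move costs at most $\kappa h$ times its value, which gives the bound on $Z$.

At the end $\Phi(h)<\Theta_I<1$, so $\Phi(h)=0$. By Lemma A.6(2), the distance from excess to deficit is at least $h$. Lemma A.6(1) now gives $\pi$. ∎

## D The cascade

**Lemma D.1.** Fix $\delta>0$. Consider an ordinary instance with a tight pair of deficiency $F\le4r/H$. Let $k$ be a power of two, larger than a constant depending on $\delta$ and $\kappa$, with $kF\le4r$. In $\tilde O(r^{\eta'}H^2\mathcal T)$ operations we can find $\pi\in\{0,\dots,k\}^V$ with
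$$D(\pi)\ge\max\{D(0),\mathrm{OPT}_k-\delta kF\}.$$

### D.1 The relaxation

Consider a state with base $B$. Shift its weights into $[0,2^L)$, where $L=O(\log n)$. An *$\ell$-interval* is a dyadic interval of length $2^\ell$, and we also use this term for the set of elements whose weights lie in it.

Let $\mathcal F_\ell$ be the family of bases that contain a base of $\{e:p_e<m2^\ell\}$ for every integer $m$. Then
$$\mathcal F_0\subseteq\mathcal F_1\subseteq\dots\subseteq\mathcal F_L,$$
where $\mathcal F_0$ consists of the tight bases and $\mathcal F_L$ of all bases. The tableau of a base in $\mathcal F_\ell$ is block triangular: $K_{ij}=0$ if $i$ lies in a higher $\ell$-interval than $j$.

For $1\le\ell\le L$, fix a *reference* $B_\ell\in\mathcal F_{\ell-1}$. Let $\mathcal Y_\ell$ consist of the sets obtained from $B_\ell$ as follows. In each $\ell$-interval, remove a subset $I$ of the lower half and add a subset $J$ of the upper half, where $K[I,J]$ is nonsingular in the tableau of $B_\ell$.

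By triangularity, $\mathcal Y_\ell\subseteq\mathcal F_\ell$. After its fixed elements are contracted or deleted, $\mathcal Y_\ell$ is the family of bases of a linear matroid. It is represented by these blocks of the tableau. Put $\mathcal Y_0=\mathcal F_0$.

**Claim D.2.** For any choice of references, every base has the form (1) with $Y_\ell\in\mathcal Y_\ell$.

*Proof.* It suffices to show that for $X\in\mathcal F_\ell$ there are $Y\in\mathcal Y_\ell$ and $X'\in\mathcal F_{\ell-1}$ with $X+B_\ell=Y+X'$. We then apply this for $\ell=L,\dots,1$.

Fix an $\ell$-interval. Let $I_0$ and $J_0$ be the parts of $B_\ell\setminus X$ and $X\setminus B_\ell$ inside it. Since both bases lie in $\mathcal F_\ell$, the matrix $K[I_0,J_0]$ is square and nonsingular. Its block with upper rows and lower columns is zero.

Let $m$ be the number of lower rows minus the number of lower columns. Every nonzero term of the determinant uses exactly $m$ entries from the block with lower rows and upper columns. Grouping terms by the rows and columns of these entries gives
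$$\det K[I_0,J_0]=\sum_{I,J}\pm\det K[I,J]\,\det K[I_0\setminus I,J_0\setminus J].$$
Here $I$ ranges over the $m$-sets of lower rows, and $J$ over the $m$-sets of upper columns.

Choose a nonzero summand in each interval. Obtain $Y$ from $B_\ell$ by making the exchanges $(I,J)$, and $X'$ by making the exchanges $(I_0\setminus I,J_0\setminus J)$. Both are bases, by triangularity. The base $X'$ has as many elements as $B_\ell$ in every $(\ell-1)$-interval, so it lies in $\mathcal F_{\ell-1}$. ∎

The *relaxed instance* is the direct sum of the matroids $\mathcal Y_0,\dots,\mathcal Y_L$. Elements keep their labels and signs. In copy $0$ all weights are zero. In copy $\ell\ge1$, the weight of $e$ is $p_e$ minus the midpoint of its $\ell$-interval. Choose the offsets so that, for every base $Y=(Y_0,\dots,Y_L)$,
$$\tilde{\mathcal L}(Y,\xi)=\mathcal L(x(Y),\xi),$$
with $x(Y)$ given by (1). This is possible because each $Y_\ell$ has a fixed number of elements in each $\ell$-interval.

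Claim D.2 gives $\tilde D\le D$. The base $\tilde B=(B,B_1,\dots,B_L)$ is flat and has $x(\tilde B)=B$, so its imbalance is $\partial B$. The relaxation multiplies the size, rank and label multiplicity by at most $L+1$. The standing assumptions therefore survive any constant number of nested relaxations.

### D.2 The algorithm

Fix a constant $s$ and an integer $h$. For $0\le j\le s$, the following procedure takes a state with imbalance $d$ and a parameter $\gamma\in(0,1)$. It returns a base $X$, a balanced vector $d'\sqsubseteq d$, and $\pi\in\{0,\dots,jh\}^V$.

**Procedure** $\textsf{Cascade}_j(B,\gamma)$

1. If $j=0$, return $(B,d,0)$.
2. Set all $B_\ell=B$. Let $T=\lceil2L/\gamma\rceil$ and $\gamma'=\gamma/(48T)$.
3. For $t=1,\dots,T$:
   - Build the relaxed instance. Apply Lemma C.1 at $\tilde B$ to get $B',p',\pi^1$.
   - Call $\textsf{Cascade}_{j-1}(B',\gamma')$ on the relaxed instance with weights $p'+\sigma\pi^1$. Let the result be $(Y,d',\pi^2)$.
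   - Record $(Y_L,d',\pi^1+\pi^2)$.
   - Set $B_\ell\leftarrow Y_{\ell-1}$ for all $1\le\ell\le L$.
4. Return a uniformly random record.

The update is legal because $Y_{\ell-1}\in\mathcal F_{\ell-1}$. For constant $s$ and $1/\gamma=\tilde O(1)$, the procedure calls Lemma C.1 only $\tilde O(1)$ times.

For a vector $\xi\in\mathbb R^V$, measure the error of the output by
$$\Delta=\mathcal L(X,\xi)-\langle\xi,d'\rangle+jh|d'|-D(\pi).$$
Also define
$$\Xi=\Psi_\xi(B)+(\operatorname{osc}\xi+\kappa sh)F.$$

**Claim D.3.** For every $\xi$ fixed before the call, $\mathbb E\,\Delta\le\kappa hF+\gamma\,\Xi$.

*Proof.* For $j=0$ we have $\Delta=0$. Let $j\ge1$, and write $\Psi=\Psi_\xi$. This function is affine and is nonnegative on bases. Put $S_t=\sum_{\ell=1}^L\Psi(B_\ell)$ at the start of round $t$, so that $S_1\le L\,\Xi$. By (2),
$$\Psi(x(Y))=\Psi(Y_L)+S_{t+1}-S_t.\tag{6}$$
Define the error of round $t$ in the relaxed instance by
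$$\tilde\Delta_t=\mathcal L(x(Y),\xi)-\langle\xi,d'\rangle+jh|d'|-\tilde D(\pi^1+\pi^2).$$

*One round.* Let $\Lambda\le\kappa h(F-F')$ be the total absolute weight zeroed by Lemma C.1. Zeroing changes the weight difference between any two bases by at most $\Lambda$. Moreover $\langle\pi^1,d'\rangle=h|d'|$, since $d'\sqsubseteq\partial B'$. Hence $\tilde\Delta_t\le\Lambda+\Delta'$, where $\Delta'$ is the error of the inner call for the vector $\xi-\pi^1$. That vector is fixed before the inner call.

We bound the corresponding quantity $\Xi'$. For every relaxed base $Y$,
$$\tilde{\mathcal L}(\tilde B,\xi)-\tilde{\mathcal L}(Y,\xi)=\Psi(B)+S_t-\sum_{\ell=0}^L\Psi(Y_\ell)\le\Psi(B)+S_t.$$
Replacing $\tilde B$ by $B'$ adds at most $\Lambda+F\operatorname{osc}\xi$. Zeroing the weights adds at most another $\Lambda$. Therefore
$$\Xi'\le\Psi(B)+S_t+2\Lambda+(2\operatorname{osc}\xi+h+\kappa sh)F\le S_t+4\Xi.$$
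By induction, conditionally on the earlier rounds,
$$\mathbb E\,\tilde\Delta_t\le\kappa hF+\gamma'(S_t+4\Xi).\tag{7}$$

*Growth of $S_t$.* We have $\tilde D(\pi^1+\pi^2)\le p(B)+jhF$ and $D(\xi)=p(B)+\langle\xi,d\rangle-\Psi(B)$. These give
$$\Psi(x(Y))\le\tilde\Delta_t+\Psi(B)+\langle\xi,d'-d\rangle+jhF\le\tilde\Delta_t+\Xi.$$
Together with (6), (7) and $\Psi(Y_L)\ge0$, this yields
$$\mathbb E\,S_{t+1}\le(1+\gamma')\,\mathbb E\,S_t+6\Xi.$$
Since $\gamma'\le1/T$ and $L\le T$, we obtain $\mathbb E\,S_t\le20T\,\Xi$ for all $t\le T$.

*Telescoping.* By (6) and $\tilde D\le D$, the error of record $t$ is at most $\tilde\Delta_t+S_t-S_{t+1}$. Average over $t$ and use $S_{T+1}\ge0$:
$$\mathbb E\,\Delta\le\kappa hF+24T\gamma'\,\Xi+\frac{L\,\Xi}{T}\le\kappa hF+\gamma\,\Xi.\qquad∎$$

### D.3 Proof of Lemma D.1

On each side, sort the weights and shrink every gap larger than $k+1$ to $k+1$. Potentials in $[0,k]^V$ cannot reverse the order across such a gap. So this changes $D$ on the box only by a constant, and it makes the range of the weights polynomial.

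Let $s\ge4\kappa/\delta$ be a power of two. Put $h=k/s$ and $\gamma=\delta/(4(\kappa+2))$, and run $\textsf{Cascade}_s$.

For the analysis, let $\xi$ maximize $D$ on $[0,k]^V$. Since $D(\xi)\ge D(0)=p(B)$, we have $\Psi_\xi(B)\le kF$. Thus $\Xi\le(\kappa+2)kF$.

Also $\mathcal L(X,\xi)\ge\mathrm{OPT}_k$ and $\langle\xi,d'\rangle\le k|d'|$. Hence $\Delta\ge\mathrm{OPT}_k-D(\pi)\ge0$, and Claim D.3 gives
$$\mathbb E[\mathrm{OPT}_k-D(\pi)]\le\delta kF/2.$$
Repeat the procedure $O(\log n)$ times, evaluate $D$ greedily, and return the best of these vectors and $0$. Markov's inequality finishes the proof. ∎

## E Combining the cascade with scaling

Choose a constant power of two $\Gamma\ge16$ with $2^{-\eta'}+4\Gamma^{-\eta'}<1$, and let $\delta=1/(8\Gamma)$. Take $H=\Theta(r^\eta)$ larger than $\Gamma$ and the constant in Lemma D.1.

**Lemma E.1.** Given a splitting of gap at most $G\le r$ and a power of two $k=O(r)$, we can find a splitting of no smaller value and a tight pair of deficiency at most $2G/k$. The cost is $\tilde O(k^{\eta'}r^{\eta'}H^2\mathcal T)$.

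*Proof.* For $k\le H$, use Lemma A.7(2). Otherwise recurse with $k/2$. This gives a splitting $(p,q)$ and a tight pair of deficiency $F\le4G/k$. Apply Lemma D.1 to get $\pi$ with
$$\mathrm{OPT}_k-D(\pi)\le\delta kF\le\frac G{2\Gamma}.$$

*An auxiliary instance.* Let $R=\lfloor G/k\rfloor$. Enlarge each matroid by a direct summand that is uniform of rank $R$, represented by a Vandermonde matrix. The elements and their split weights are as follows, where $e$ ranges over the original elements.

| Element | First matroid | Second matroid | Split weight |
|---|---|---|---|
| $e$ | $a_e$ | $b_e$ | $(p_e+\pi_e,\ q_e-\pi_e)$ |
| $e'$ | $a_e$ | uniform part | $(p_e+\pi_e,\ k-\pi_e)$ |
| $e''$ | uniform part | $b_e$ | $(\pi_e,\ q_e-\pi_e)$ |
| $R$ fillers | uniform part | uniform part | $(0,0)$ |

This splitting has value $D(\pi)$.

A pair $(X_1,X_2)$ attaining $\mathrm{OPT}_k$ has deficiency at most $R$, because $\mathrm{OPT}_k\le D(0)+G$. Use $e$ on $X_1\cap X_2$, use $e'$ on $X_1\setminus X_2$, use $e''$ on $X_2\setminus X_1$, and complete with fillers. This is a common base of weight $\mathrm{OPT}_k$. So the auxiliary splitting has gap at most $G/(2\Gamma)$.

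Recurse on the auxiliary instance with $k/\Gamma$. We get a splitting $(\tilde p,\tilde q)$ of value at least $D(\pi)$, and a tight pair of deficiency $\tilde F\le G/k$.

*Returning to the original instance.* Put
$$p'_e=\min(\tilde p_e,\tilde p_{e'}),\qquad q'_e=\min(\tilde q_e,\tilde q_{e''}).$$
Then $p'+q'\le w$. The two uniform parts contribute at most zero to the auxiliary value, since the fillers form a common base of them with weight zero. So the minimum $p'$-weight and the minimum $q'$-weight sum to at least $D(\pi)$.

Call an original element *clean* if it belongs to both bases of the auxiliary tight pair. These bases share all but $\tilde F$ of their elements, and at most $2R$ of the shared elements are auxiliary. So at most $R+\tilde F$ elements of an original base can be missing from the clean set.

For clean $e$, tightness gives $p'_e=\tilde p_e$ and $q'_e=\tilde q_e$. Thus $p'_e+q'_e=w_e$. For the other elements, raise $p'_e$ to $w_e-q'_e$. We now have a splitting, and its value is at least $D(\pi)\ge D(0)$.

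Raising other weights does not remove a clean element from the greedy base, if ties favor clean elements. So there is a tight pair that shares all clean elements. Its deficiency is at most $R+\tilde F\le2G/k$.

*Running time.* The auxiliary instance has at most four times as many elements. The ranks stay $O(r)$, because $G$ decreases geometrically with the depth. Weight each call by its relative number of elements. The total weight $t(k)$ satisfies
$$t(k)\le t(k/2)+1+4\,t(k/\Gamma),$$
so $t(k)=O(k^{\eta'})$.

The largest change $m(k)$ in an entry of the splitting satisfies $m(k)\le m(k/2)+k+3m(k/\Gamma)$. Hence $m(k)=O(k)$, and all integers remain short. ∎

### Proof of Theorem 4.1

Add $W$ to all weights, and introduce their bits from most to least significant. For the zero weight vector, Fact A.3 gives a solution with the zero splitting.

Suppose $(p,q)$ has gap zero, and let $u\in\{0,1\}^n$ be the next bit vector. Then $(2p+u,2q)$ has gap at most $r$ for the new weights. Apply Lemma E.1 with a power of two $k\in(2r,4r]$. The resulting deficiency is less than one, so we obtain a common base and a splitting of gap zero. This certificate can be checked, and a failed scale can be repeated. The cost per bit is (3).

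Let $\beta^*$ be the infimum of the achievable exponents. It is finite by Fact A.2. By (3), if $\beta$ is achievable, then so is
$$\max\{\omega+8\eta,\ \beta-\eta(\beta-2)\}+2\eta'$$
for all small $\eta,\eta'>0$.

Suppose $\beta^*>\omega$. Fix $\eta$ with $\omega+8\eta<\beta^*$. Since $\beta^*>2$, taking $\beta$ close to $\beta^*$ and $\eta'$ small gives an achievable exponent below $\beta^*$. This is a contradiction, so $\beta^*\le\omega$.

Now use (3) once more, with $\beta=\omega+\epsilon/2$ and sufficiently small $\eta,\eta'$. Since $r\le n$, the total cost is $\tilde O(nr^{\omega-1+\epsilon}\log(2W))$.

Finally, to find a maximum-weight common independent set, negate the weights and add $r$ elements of weight zero with independent random vectors. With high probability, a fixed optimal set extends by these elements to a common base. Conversely, every common base restricts to a common independent set of the original instance. ∎
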